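\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}

\newcommand{\R}{\mathbf{R}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\bdry}{\partial}
\DeclareMathOperator{\im}{im}

\begin{document}

\title[Tight contact structures and rational genus]
{Tight contact structures from knots of small rational genus}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A rational homology sphere carries a tight contact structure, positive or
negative, as soon as it contains a knot with irreducible exterior and rational
genus less than $1/2$. The constant is sharp. As a consequence, away from the
multislopes with positive first Betti number, all but finitely many irreducible
Dehn fillings of any link exterior carry a tight contact structure.
\end{abstract}
\maketitle

%---------------------------------------------------------------
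\section{Introduction}
%---------------------------------------------------------------

The work of Gabai \cite{Ga} and of Eliashberg and Thurston \cite{ET} provides
tight contact structures of both signs on every closed, oriented, irreducible
3-manifold with $b_1>0$. Rational homology spheres behave differently. Etnyre and
Honda \cite{EH} discovered that the Poincar\'e sphere $P$ has tight structures of
only one sign, so that $P\#\overline{P}$ has none at all. Lisca and Stipsicz
\cite{LS} later showed that the Seifert fibered spaces without positive tight
structures are exactly the manifolds $S^3_{2n-1}(T_{2,2n+1})$. Irreducible
toroidal manifolds always have tight structures \cite{Co, HKM1}. It is still
unknown whether every irreducible 3-manifold has a tight structure of some sign.

The constructions available on hyperbolic rational homology spheres start from
extra data. This may be a taut foliation (see \cite{MZ}), a suitable fibered knot
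\cite{Con, HP}, or a special surgery description \cite{MS}. Most recently Li, Wan
and Zhou \cite{LWZ} treated all negative surgeries on all knots in $S^3$. Here we
give a criterion which, like the condition $b_1>0$, involves nothing but homology
and embedded surfaces.

Let $K$ be a knot in an oriented rational homology sphere $Y$, with exterior $M$
and meridian $\mu$. The {\em rational genus} of $K$ \cite{CG} is
\[
\|K\|=\frac{\|\varphi\|}{2\,|\varphi(\mu)|},
\]
where $\varphi$ is any nonzero class in $H^1(M;\R)$ and $\|\varphi\|$ is its
Thurston norm. A null-homologous knot of genus $g\geq1$ has $\|K\|=g-\frac12$.

\begin{thm}\label{thm:main}
Let $Y$ be an oriented rational homology sphere containing a knot $K$ with
irreducible exterior and $\|K\|<\frac12$. Then $Y$ carries a tight contact
structure, positive or negative. If $Y$ is an L-space, it carries tight contact
structures of both signs.
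\end{thm}

The known nonexistence results occur exactly at the threshold. The L-space
$S^3_{2n-1}(T_{2,2n+1})$ has no positive tight structure, and the core of the
surgery has rational genus $\frac12$. In $P\#\overline{P}$, take the connected
sum of two singular fibers, one from each summand, and form a Whitehead double.
This knot has irreducible exterior and genus one. Hence neither assertion of
Theorem~\ref{thm:main} holds for $\|K\|=\frac12$.

Turaev's function $\Theta$ on $H_1(Y;\Z)$ assigns to a class the infimum of
$2\|K\|$ over the knots representing it \cite{T}. It is the analogue of the
Thurston norm for torsion classes.

\begin{cor}\label{cor:theta}
Let $Y$ be a closed, oriented, irreducible 3-manifold with no tight contact
structure of either sign. Then $Y$ is a rational homology sphere with
$\Theta(a)\geq1$ for every $a\neq0$, and $Y$ contains no closed nonorientable
surface of genus at most three.
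\end{cor}

The main application is to Dehn filling. Let $N$ be a compact, connected,
oriented 3-manifold bounded by tori $T_1,\dots,T_k$. A {\em multislope} is a
choice of a line in each $H_1(T_i;\R)$. Call it {\em degenerate} if these lines
fail to span $H_1(N;\R)$. A rational multislope $r$ is thus degenerate exactly
when the filling $N(r)$ has $b_1>0$. For a link in $S^3$, the degenerate
multislopes form the hypersurface on which the linking matrix is singular.

\begin{thm}\label{thm:filling}
Let $U$ be any neighborhood of the set of degenerate multislopes of $N$. There
are only finitely many rational multislopes $r\notin U$ for which $N(r)$ is
irreducible and has no tight contact structure of either sign. There are only
finitely many $r\notin U$ for which $N(r)$ is an irreducible L-space with no
positive tight contact structure.
\end{thm}

The exceptional set here is finite however many boundary tori there are. It can
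also be estimated.

\begin{cor}\label{cor:crossing}
Let $L\subset S^3$ have a diagram with $c\geq1$ crossings. Let $Y$ be obtained
by surgery on $L$ with rational coefficients $r_i$, of arbitrary signs, such that
$|r_i|>3c/2$ for all $i$. If $Y$ is irreducible, then it carries a tight contact
structure, positive or negative.
\end{cor}

These results do not settle the existence problem for hyperbolic manifolds, and
outside the class of L-spaces we cannot prescribe the sign. For irreducible $Y$
the second gap would be closed by the L-space conjecture, which predicts a taut
foliation in that case.

The proof treats the two orientations together. A taut foliation of $M$ yields a
fillable contact structure on the double $M\cup-M$. We show that if neither $Y$
nor $-Y$ had a positive tight structure, then Floer homology would see more than
a half twist on each side of the middle torus. The two would add up to Giroux
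torsion, which is incompatible with fillability.

Several ingredients have appeared before. The idea of starting with a tight
structure on the exterior that comes from Gabai's theory, and asking whether it
survives a filling, is used in \cite{LWZ}, the work closest to ours. The calculus
of stabilization maps comes from \cite{SV, Go, EVZ}. The symplectic form in
Section~\ref{sec:double} is that of \cite{ET}. The role of the bound $\frac12$ in
the Floer homology of knots in L-spaces was found by Rasmussen \cite{R} and
Hedden \cite{He}. The immersed curves of \cite{HRW} suggested the argument, but
are not used in it.

%---------------------------------------------------------------
\section{Convex tori and Floer homology}\label{sec:prelim}
%---------------------------------------------------------------

We use convex surface theory as developed in \cite{H}. From now on contact
structures are cooriented, and positive unless we say otherwise. Convex tori have
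two dividing curves. Floer homology has coefficients in $\Z/2$.

Until Section~\ref{sec:fillings}, $M$ is the exterior of a knot $K$ in a rational
homology sphere $Y$, and $T=\bdry M$. We assume that $M$ is irreducible. If $M$
is a solid torus, then $Y$ is $S^3$ or a lens space and Theorem~\ref{thm:main}
holds, so we exclude this case.

\subsection{Basic slices}\label{sec:slices}
For each slope on $T$ fix a dividing set, with signs on its complementary annuli.
We denote it by $\Gamma_v$, where $\pm v\in H_1(T;\Z)$ are the primitive vectors
of that slope. As layers are attached to the outside of $M$, the boundary slope
rotates in a fixed direction. Let $(v,v')$ be a basis of $H_1(T;\Z)$ in which $v'$
follows $v$ in this direction. We need the following facts from \cite{H}.

There are two {\em basic slices} from $v$ to $v'$. Their relative Euler classes
are dual to $\pm(v'-v)$, and we call $\pm$ the {\em sign} of the slice. A slice
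from $v$ to $v+v'$ followed by a slice from $v+v'$ to $v'$ is overtwisted if the
two signs differ. If they agree, the union is the basic slice from $v$ to $v'$
with the same sign. Finally, a stack of basic slices with total rotation greater
than $2\pi$ is either overtwisted or is the standard universally tight rotating
layer. In the second case it contains a basic slice with a full twist inserted.

\vskip.1in
\noindent
{\bf Warning:} The sign refers to a pair of vectors. Replacing $(v,v')$ by
$(-v,-v')$ reverses it.

\subsection{Gluing maps}\label{sec:gluing}
A compact contact manifold $(X,\xi)$ with convex boundary and dividing set
$\Gamma$ has an invariant $EH(\xi)\in SFH(-X,-\Gamma)$, which is zero if $\xi$ is
overtwisted \cite{HKM2}. For a closed manifold with a Darboux ball removed, it is
the Ozsv\'ath--Szab\'o class $c(\xi)\in\widehat{HF}$.

Attaching a contact manifold $E$ along the boundary of $X$ induces a linear map
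$\Phi_E$ on sutured Floer homology \cite{HKM3, JZ}. These maps carry contact
invariants to contact invariants, and they respect composition and disjoint
union. It follows that $\Phi_E=0$ if the interior of $E$ contains a submanifold
$E_0$ with convex boundary and $EH(E_0)=0$. Indeed, $\Phi_E$ then factors through
the map $w\mapsto w\otimes EH(E_0)$.

Ghiggini, Honda and Van Horn-Morris \cite{GHV} showed that a basic slice with a
full twist inserted has $EH=0$. By Section~\ref{sec:slices} we may state this as
follows.

\begin{thm}[\cite{GHV}]\label{thm:torsion}
A stack of basic slices with total rotation greater than $2\pi$ has $EH=0$.
\end{thm}

Write $H(v)=SFH(-M,-\Gamma_v)$, so that $H(v)=H(-v)$. On a torus, Honda's bypass
exact triangle takes the following form (see \cite{EVZ}).

\begin{thm}[Bypass triangle]\label{thm:triangle}
Let $B$ be a basic slice from $v$ to $v+v'$, and let $B'$ be the basic slice from
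$v+v'$ to $v'$ with the opposite sign. Then
\[
H(v)\xrightarrow{\ \Phi_B\ }H(v+v')\xrightarrow{\ \Phi_{B'}\ }H(v')
\]
is exact.
\end{thm}

\subsection{The Euler grading}
Let $\varphi$ generate $H^1(M;\Z)$ and put $\kappa=\|\varphi\|$. Choose a dual
surface $F$ with $\chi(F)=-\kappa$, with coherently oriented boundary and no
closed components.

The group $H(v)$ splits over relative spin$^c$ structures. Evaluating the
relative Euler class on $F$ gives an integer grading $e$ on $H(v)$. We use the
usual trivialization along a convex torus \cite{H}, so that the class of a
contact structure in which $F$ is convex has grading $\chi(F_+)-\chi(F_-)$. The
map induced by a basic slice is homogeneous: it extends each relative spin$^c$
structure by the contact planes of the slice. Thus a slice with Euler class dual
to $a\in H_1(T)$ shifts $e$ by $\varphi(a)$.

The curve $\bdry F$ meets $\Gamma_v$ in $2|\varphi(v)|$ points. Juh\'asz's
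adjunction inequality \cite{J}, applied to $F$ and $-F$, says that when
$\varphi(v)\neq0$ every nonzero homogeneous $w\in H(v)$ satisfies
\begin{equation}\label{eqn:adj}
|e(w)|\leq\kappa+|\varphi(v)|.
\end{equation}

The group $H(\mu)$ is $\widehat{HFK}(-Y,K)$. Two of its relative spin$^c$
structures lie over the same spin$^c$ structure on $Y$ exactly when they differ
by a multiple of $\mu$. Adding $\mu$ changes the Alexander grading by one, and it
changes $e$ by $\pm2\varphi(\mu)$.

\subsection{Stabilization}
Write the longitudes of $K$ as $\ell_n=\ell_0+n\mu$. We orient $\mu$ so that
stabilizing a Legendrian representative changes its contact framing from $\ell_n$
to $\ell_{n+1}$. Choose the sign of $\varphi$ so that $p=\varphi(\mu)$ is
positive, and put $q_n=\varphi(\ell_n)=q_0+np$. The condition $\|K\|<\frac12$ now
reads
\[
\kappa<p.
\]
The basic slices of sign $\pm$ for the bases $(\ell_n,\ell_{n+1})$,
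$(\ell_n,\mu)$ and $(-\mu,\ell_n)$ induce maps
\begin{align*}
\sigma_\pm&\colon H(\ell_n)\to H(\ell_{n+1}) &&\text{of degree }\pm p,\\
\pi_\pm&\colon H(\ell_n)\to H(\mu) &&\text{of degree }\pm(p-q_n),\\
\iota_\pm&\colon H(\mu)\to H(\ell_n) &&\text{of degree }\pm(p+q_n).
\end{align*}
They satisfy
\begin{equation}\label{eqn:rel}
\pi_\pm\sigma_\pm=\pi_\pm,\qquad \ker\sigma_\mp=\im\iota_\pm,\qquad
\ker\iota_\pm=\im\pi_\pm .
\end{equation}
In the last relation $\iota_\pm$ has target $H(\ell_n)$ and $\pi_\pm$ has source
$H(\ell_{n+1})$.

The first relation is the stacking rule for the triple
$(\ell_n,\ell_{n+1},\mu)$. The second is Theorem~\ref{thm:triangle} for
$(-\mu,\ell_n,\ell_{n+1})$. The third is Theorem~\ref{thm:triangle} for
$(-\ell_{n+1},-\mu,\ell_n)$, where by the Warning the slice inducing $\pi_\pm$
has sign $\mp$.

The slices inducing $\sigma_\pm$ are those added to the exterior of a Legendrian
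knot by its two stabilizations. This gives a test for tightness.

\begin{lemma}\label{lem:loose}
Let $\eta$ be a contact structure on $M$ with dividing set $\Gamma_{\ell_n}$. If
$Y$ has no positive tight contact structure, then
$\sigma_-^a\sigma_+^b\,EH(\eta)=0$ for some $a,b\geq0$.
\end{lemma}

\begin{proof}
Glue in the standard neighborhood of a Legendrian knot $L$. The result is a
contact structure on $Y$, which must be overtwisted. Choose a Legendrian knot
$L'$, smoothly isotopic to $L$ and disjoint from an overtwisted disk. Its
stabilizations can be taken disjoint from the disk too. Smoothly isotopic
Legendrian knots in any contact 3-manifold have a common stabilization
\cite{FT, DG}. Hence some stabilization of $L$ has overtwisted exterior.
\end{proof}

%---------------------------------------------------------------
\section{Filling the double}\label{sec:double}
%---------------------------------------------------------------

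In this section we construct one contact structure on $M$ and another on $-M$,
and tie them together by a symplectic filling. The rational genus plays no role
yet. Let $DM=M\cup_T-M$.

\begin{lemma}\label{lem:double}
There is a contact structure $\xi$ on $DM$ with $c(\xi)\neq0$, in which $T$ is
convex with slope $\mu$ and has a basic slice adjacent to it on each side.
\end{lemma}

\subsection{The foliation}
By \cite[Theorem 5.5]{Ga}, a norm minimizing surface dual to $\varphi$ is a union
of leaves of a cooriented taut foliation $\mathcal F$ of $M$. The foliation is
transverse to $T$, and $\mathcal F|_T$ has no Reeb components. It may be taken
smooth, because the surface has no torus components.

The closed leaves of $\mathcal F|_T$ are parallel and coherently oriented, and
all other leaves spiral onto them. So every asymptotic cycle is a positive
multiple of one class $\lambda$, and $\varphi(\lambda)=0$. Since
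$\varphi(\mu)\neq0$, some primitive class in $H^1(T;\Z)$ vanishes on $\mu$ and is
positive on $\lambda$. By Schwartzman's criterion \cite{Sc}, it is represented by
a fibration $\theta\colon T\to S^1$ with fibers transverse to $\mathcal F$. These
fibers are meridians.

Choose a collar $(-1,0]\times T$ on which $\mathcal F$ is a product. Give it
coordinates $(s,\theta,z)$, with $z$ running along the meridians, so that
$\bdry_z$ is positively transverse to $\mathcal F$ and
$\mathrm{vol}=ds\wedge d\theta\wedge dz$ is positive.

There is a closed 2-form $\omega$ on $M$ which is positive on $\mathcal F$ and
equals $ds\wedge d\theta$ near $T$. To build it, start with
$\rho(s)\,ds\wedge d\theta$, where $\rho\geq0$ is supported in the collar and
equals $1$ near $s=0$. Every interior point lies on a closed transversal in the
interior of $M$. A thin tube around the transversal supports a closed 2-form,
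pulled back from a disk, which is nonnegative on $\mathcal F$ and positive near
that point. Adding finitely many of these gives $\omega$.

The double of $\mathcal F$ is a smooth foliation of $DM$ with a compact leaf that
is not a sphere. By \cite{ET} it can be $C^0$-approximated by positive and by
negative contact structures. Restricting to $M$, we obtain 1-forms $\alpha_\pm$
with
\begin{equation}\label{eqn:pair}
\pm\,\alpha_\pm\wedge d\alpha_\pm>0,\qquad \alpha_\pm\wedge\omega>0 .
\end{equation}

\subsection{Straightening the end}
Let $\widehat M=M\cup([0,\infty)\times T)$. We extend $\alpha_\pm$ and $\omega$
to $\widehat M$, keeping (\ref{eqn:pair}), so that they become standard at
infinity.

After rescaling, $\alpha_\pm=dz+f_\pm\,d\theta+g_\pm\,ds$ near $T$. Extend
$f_\pm$ and $g_\pm$ so that they vanish for $s\geq1$. The forms are still contact
for $s\leq\delta$, for some $\delta>0$. If $u=u(s)$, then replacing $\alpha_\pm$
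by $\alpha_\pm\pm u\,d\theta$ adds
\[
(u'+u\,\bdry_zg_\pm)\,\mathrm{vol}
\]
to $\pm\alpha_\pm\wedge d\alpha_\pm$. Take $u=0$ for $s\leq0$ and
$u=Ae^{Cs-1/s}$ for $s>0$, where $C\geq1+\max|\bdry_zg_\pm|$. The added term is
then at least $u\,\mathrm{vol}$. For large $A$ the new forms are therefore
contact everywhere, with the required signs. We keep the names $\alpha_\pm$.

Extend $\omega$ as $h(s)\,ds\wedge d\theta$, where $h>0$, $h=1$ near $s=0$, and
$h=u'$ for $s\geq1$. Then (\ref{eqn:pair}) holds on $\widehat M$. On the end
$\{s\geq1\}$ we may use $u\geq u_0=u(1)>0$ as a coordinate, and there
\[
\alpha_\pm=dz\pm u\,d\theta,\qquad \omega=du\wedge d\theta .
\]

\subsection{The symplectic form}
Let $\alpha=\frac12(\alpha_++\alpha_-)$. Then $\alpha\wedge\omega>0$, and
$\alpha=dz$ on the end. On $[-1,1]\times\widehat M$, with first coordinate $t$,
put
\[
\Omega=\omega+\varepsilon\,d(t\alpha).
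\]
We have
$\Omega^2=2\varepsilon\,dt\wedge\alpha\wedge(\omega+\varepsilon t\,d\alpha)$. As
$d\alpha$ has compact support, we may fix $\varepsilon>0$ so small that $\Omega$
is symplectic and $\alpha_\pm\wedge(\omega\pm\varepsilon\,d\alpha)>0$.

Next we cut off the end. In the half-strip $\{u\geq u_0,\ |t|\leq1\}$ choose a
smooth U-shaped arc $\gamma(\tau)=(u(\tau),t(\tau))$ from $(u_0,1)$ to
$(u_0,-1)$. We require that $t$ be constant near the endpoints, that
$\dot t\leq0$ and $t\dot u\geq0$ everywhere, and that $\dot t<0$ where $t=0$. Let
$W$ be the compact region bounded by $\{\pm1\}\times\{s\leq1\}$ and
$\gamma\times T$. It retracts to $M$, and $\bdry W=DM$.

Define a 1-form on $\bdry W$ by
\[
\beta=\begin{cases}
\ \alpha_+ &\text{on }\{1\}\times\{s\leq1\},\\
\ t\,dz+u\,d\theta &\text{on }\gamma\times T,\\
\ -\alpha_- &\text{on }\{-1\}\times\{s\leq1\}.
\end{cases}
\]
The three formulas fit together smoothly. On the first and third pieces, both
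$\beta\wedge d\beta$ and $\beta\wedge\Omega$ are positive for the boundary
orientation. On the second,
\begin{align*}
\beta\wedge d\beta&=(t\dot u-u\dot t)\,d\tau\wedge d\theta\wedge dz,\\
\beta\wedge\Omega&=(t\dot u-\varepsilon u\dot t)\,d\tau\wedge d\theta\wedge dz .
\end{align*}
The terms $t\dot u$ and $-u\dot t$ are nonnegative and never vanish together. So
$\xi=\ker\beta$ is a contact structure, weakly filled by $(W,\Omega)$.

\begin{proof}[Proof of Lemma~\ref{lem:double}]
Since $H^2(W;\R)=H^2(M;\R)=0$, the form $\Omega$ is exact. A weak filling that is
exact near its boundary can be deformed to a strong filling \cite{El}, and
strongly fillable structures have $c(\xi)\neq0$ \cite{Gh}.

Take $T\subset DM$ to be the torus $\{t=0\}$. Its characteristic foliation
consists of meridians. The nearby tori $\gamma(\tau)\times T$ have linear
characteristic foliations whose slope varies strictly monotonically with $\tau$.
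Hence on each side of $T$ there is a nearby torus whose slope is a longitude of
$K$. Perturb these three tori to be convex. The two regions between them are
basic slices \cite{H}.
\end{proof}

%---------------------------------------------------------------
\section{Thinning the exterior}\label{sec:thin}
%---------------------------------------------------------------

We now assume $\kappa<p$. Our plan is to show that if $Y$ has no positive tight
structure, then more than a half twist can be peeled off $M$. The peeling takes
place in Floer homology only. The class which is left over need not come from a
contact structure, and this will do no harm.

\subsection{Peeling a half twist}

\begin{lemma}\label{lem:peel}
Suppose that $\kappa<p$ and that $Y$ has no positive tight contact structure. Let
$x\in H(\mu)$ be the invariant of a contact structure on $M$ which has a basic
slice adjacent to its boundary, and assume $x\neq0$. Then:
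\begin{enumerate}
\item $H(\mu)$ is nonzero in two relative spin$^c$ structures which differ by
$\mu$;
\item $x$ lies in the image of $\Phi_B$ for a stack $B$ of three basic slices
with total rotation greater than $\pi$.
\end{enumerate}
\end{lemma}

\begin{proof}
Removing the basic slice leaves a contact structure whose invariant
$x_0\in H(\ell_n)$ satisfies $x=\pi_\pm x_0$. The formulas of
Section~\ref{sec:prelim} are unchanged if we exchange the subscripts $+$ and $-$
and replace $e$ by $-e$. So we may assume $x=\pi_+x_0$. By (\ref{eqn:rel}),
\begin{equation}\label{eqn:plus}
\pi_+\sigma_+^b\,x_0=x\neq0\qquad\text{for all }b\geq0 .
\end{equation}

By Lemma~\ref{lem:loose}, $\sigma_-^a\sigma_+^b\,x_0=0$ for some $a$ and $b$.
Keep $b$ fixed and take $a$ as small as possible. Then $a\geq1$ by
(\ref{eqn:plus}). The element
\[
x_1=\sigma_-^{a-1}\sigma_+^b\,x_0\in H(\ell_j),\qquad j=n+a+b-1,
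\]
is nonzero and lies in $\ker\sigma_-$. By (\ref{eqn:rel}), $x_1=\iota_+y$ for
some nonzero homogeneous $y\in H(\mu)$.

We compare gradings. We have
\begin{gather*}
e(x)=e(x_0)+p-q_n,\\
e(x_0)+(b-a+1)p=e(x_1)=e(y)+p+q_j ,
\end{gather*}
and $q_j=q_n+(a+b-1)p$. Therefore
\begin{equation}\label{eqn:drop}
e(y)=e(x)-2ap .
\end{equation}
By (\ref{eqn:adj}), both $|e(x)|$ and $|e(y)|$ are at most $\kappa+p$, which is
less than $2p$. This forces $a=1$.

The same computation can be made with the Euler classes of the slices in
$H_1(T)$, before applying $\varphi$. It gives a difference of $2\mu$. Since
$H_1(T)$ has no torsion, the relative spin$^c$ structures of $x$ and $y$ differ
by $\mu$. This proves (1).

As $a=1$, equation (\ref{eqn:plus}) gives $x=\pi_+\iota_+y$. The two slices here
rotate the boundary slope from $\mu$ back to $\mu$, through an angle of exactly
$\pi$. It remains to peel off a little more. Choose $m$ with $q_m>0$, and consider
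$\iota_-y\in H(\ell_m)$. By (\ref{eqn:drop}) we have $e(y)\leq\kappa-p$, so
$\iota_-y$ lies in grading
\[
e(y)-p-q_m\;\leq\;\kappa-2p-q_m\;<\;-\kappa-q_m .
\]
By (\ref{eqn:adj}), $\iota_-y=0$. By (\ref{eqn:rel}), $y=\pi_-w$ for some
$w\in H(\ell_{m+1})$. Thus $x=\pi_+\iota_+\pi_-w$, which proves (2).
\end{proof}

\subsection{Joining the two sides}
We can now prove the first assertion of Theorem~\ref{thm:main}. Let $\xi$ be the
contact structure of Lemma~\ref{lem:double}, and let $x$ and $x'$ be the
invariants of its restrictions to $M$ and $-M$. Let $J$ be an invariant
neighborhood of $T$ with a Darboux ball removed. Then
\[
\Phi_J(x\otimes x')=c(\xi)\neq0,
\]
so $x$ and $x'$ are both nonzero.

Suppose that neither $Y$ nor $-Y$ has a positive tight structure. The knot $K$
has the same rational genus in both, so Lemma~\ref{lem:peel} applies to $M$ and
to $-M$. It gives $x=\Phi_B(w)$ and $x'=\Phi_{B'}(w')$, where each of $B$ and
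$B'$ has rotation greater than $\pi$. Hence
\[
c(\xi)=\Phi_{B\cup J\cup B'}(w\otimes w').
\]
Glued along their outer boundaries, $B$ and $B'$ form a stack of six basic slices
with total rotation greater than $2\pi$. By Theorem~\ref{thm:torsion} this stack
has $EH=0$. After moving the Darboux ball into an invariant collar of the
boundary, we find a copy of the stack in the interior of $B\cup J\cup B'$. So
$\Phi_{B\cup J\cup B'}=0$ by Section~\ref{sec:gluing}. This contradicts
$c(\xi)\neq0$.

\subsection{L-spaces}
Now let $Y$ be an L-space. Following the idea of \cite{He, R}, we check that
$\widehat{HFK}(-Y,K)$ has rank one over each spin$^c$ structure on $Y$.

By (\ref{eqn:adj}) the grading $e$ takes values in an interval of length less
than $4p$. So over a given spin$^c$ structure the group is $V_0\oplus V_1$, where
the $V_i$ lie in consecutive Alexander gradings. In a reduced model of the knot
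Floer complex \cite{OS}, the vertical and horizontal differentials are then maps
$d\colon V_1\to V_0$ and $d'\colon V_0\to V_1$. The equation $\bdry^2=0$ gives
$dd'+d'd=0$. The two terms act on different summands, so each is zero.

The homology of $d$, and likewise that of $d'$, is $\widehat{HF}(-Y)$ in a single
spin$^c$ structure, and has rank one. Thus $d$ and $d'$ have the same rank $\nu$,
and $\dim V_0+\dim V_1=2\nu+1$. On the other hand $dd'=d'd=0$ gives
$\dim V_i\geq2\nu$ for both $i$. Hence $\nu=0$, as claimed.

Conclusion (1) of Lemma~\ref{lem:peel} is therefore false. Applying that lemma to
the class $x$ above, we see that $Y$ has a positive tight structure. The same
reasoning applies to $-Y$. The proof of Theorem~\ref{thm:main} is finished. \qed

%---------------------------------------------------------------
\section{Finding the knot}\label{sec:fillings}
%---------------------------------------------------------------

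We begin with two remarks. First, if $Y$ is irreducible and $K$ is not
null-homologous, then $K$ does not lie in a ball, so its exterior $M$ is
irreducible. Second, if $K$ is null-homologous, then $\mu$ generates $H_1(M;\Z)$
modulo torsion, and so $\varphi/\varphi(\mu)$ is an integral class. Thus, in an
irreducible rational homology sphere, Theorem~\ref{thm:main} applies to $K$ once
we find $\varphi\in H^1(M;\R)$ such that
\begin{equation}\label{eqn:test}
\|\varphi\|<|\varphi(\mu)|\qquad\text{and}\qquad
\varphi/\varphi(\mu)\text{ is not integral.}
\end{equation}

\subsection{Torsion classes and nonorientable surfaces}
\begin{proof}[Proof of Corollary~\ref{cor:theta}]
By \cite{Ga, ET} we have $b_1(Y)=0$. The inequality for $\Theta$ follows from
Theorem~\ref{thm:main} and the first remark.

Suppose $S\subset Y$ is a closed connected nonorientable surface of genus at most
three. Choose a simple closed curve $K\subset S$ with connected orientable
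complement, and let $\varphi$ be dual to $S\cap M$. Then $|\varphi(\mu)|=2$, and
$\|\varphi\|\leq1$ because $\chi(S)\geq-1$. A one-sided surface is nonzero in
$H_2(Y;\Z/2)$, so $\varphi$ is odd on some loop. Hence (\ref{eqn:test}) holds, a
contradiction.
\end{proof}

\subsection{Dehn fillings}
In a filling $N(r)$ we take $K$ to be the core of one filling torus, say the
$i$th. Let $\varphi\in H^1(N;\R)$ vanish on the slopes $r_j$ with $j\neq i$. Then
$\varphi$ extends over the exterior $M$ of $K$. Its Thurston norm does not
increase, since dual surfaces can be capped off with meridian disks.

\begin{proof}[Proof of Theorem~\ref{thm:filling}]
We may assume that $U$ is open, so its complement $X$ is compact. Fix a Euclidean
norm on each $H_1(T_i;\R)$ and a basis of each $H_1(T_i;\Z)$. Represent a
multislope in $X$ by unit vectors $t_1,\dots,t_k$. They span $H_1(N;\R)$, whose
dimension is at least $k$, so they form a basis. Let
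$\varphi_1,\dots,\varphi_k$ be the dual basis. By compactness there is a constant
$C$, independent of the multislope in $X$, which bounds $\|\varphi_i\|$ and also
the absolute values of $\varphi_i$ on the chosen basis of $H_1(T_i;\Z)$.

Let $r\in X$ be rational, with primitive vectors $r_1,\dots,r_k$, and suppose
$N(r)$ is irreducible. It is a rational homology sphere. With finitely many
exceptions, we have $|r_i|>C$ for at least one $i$. Then $\varphi=\varphi_i$
vanishes on the other slopes, and
\[
\|\varphi\|\leq C<|r_i|=|\varphi(r_i)| .
\]
On the basis of $H_1(T_i;\Z)$, the class $\varphi/\varphi(r_i)$ takes values in
$(-1,1)$ which are not both zero. So it is not integral. Thus (\ref{eqn:test})
holds, and both assertions follow from Theorem~\ref{thm:main}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:crossing}]
Let $N$ be the exterior of $L$, and identify a class in $H^1(N;\R)$ with the
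vector $v$ of its values on the meridians. A vector with all entries $\pm1$ is
dual to a Seifert surface for some orientation of $L$. By Seifert's algorithm its
Thurston norm is at most $c$. By convexity, $\|v\|\leq c\max_j|v_j|$ for every
$v$.

Let $\Lambda$ be the linking matrix, with the $r_i$ on the diagonal. In each row
the off-diagonal entries have absolute values summing to at most $c/2$. Looking
at the row in which $|v_j|$ is largest, we get
\[
\max_j|(\Lambda v)_j|>c\,\max_j|v_j|\qquad\text{for all }v\neq0 .
\]
So $\Lambda$ is invertible and $Y$ is a rational homology sphere.

Let $\varphi$ be the class given by $v=\Lambda^{-1}(1,0,\dots,0)^T$. Then
$0<\max_j|v_j|<1/c$, and so $\|\varphi\|<1$. The class $\varphi$ vanishes on every
surgery slope but the first, where its value is the denominator $q\geq1$ of
$r_1$. The entries of $v/q$ lie in $(-1,1)$ and are not all zero. Hence
(\ref{eqn:test}) holds for the core of the first surgery torus.
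\end{proof}

\end{document}
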